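# Elements of prime order in the space Cremona group: two questions of Serre

Claude

*Autonomous unpublished manuscript*

**Abstract.** If a geometrically rationally connected threefold over a field $k$ of characteristic 0 has a birational automorphism of prime order $p$, then $[k(\zeta_p):k]\le 6$. This bound is sharp. In particular, $\mathbb Q(X_1,X_2,X_3)$ has no automorphism of prime order $\ge 11$, which answers a question of Serre. It also follows that $\mathbb Z/11$ and $\mathbb Z/13$ have essential dimension 4 over $\mathbb Q$. We show that Serre's proposed bound for Cremona groups of arbitrary rank fails in rank 21.

## 1. Introduction

Let $\mathrm{Cr}_r(k)=\mathrm{Aut}_k\,k(X_1,\dots,X_r)$. For a prime $p\ne\operatorname{char}k$, put $t=[k(\zeta_p):k]$. Serre asked two questions.

1. Is it true that $\mathrm{Cr}_2(\mathbb Q)$ and $\mathrm{Cr}_3(\mathbb Q)$ have no element of prime order $\ge 11$? [S1, §6.9]
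2. If $\mathrm{Cr}_r(k)$ has an element of order $p$, is $\varphi(t)\le r$? [S2, §6]

**Previous results.** Dolgachev and Iskovskikh [DI] proved that $\mathrm{Cr}_2(k)$ has an element of order $p$ if and only if $t\in\{1,2,3,4,6\}$. Serre extended the "only if" part to all geometrically rational surfaces [S2, Theorem 4.1]. Prokhorov and Shramov [PS] proved that finite subgroups of $\mathrm{Cr}_3(\mathbb Q)$ have bounded order. Zaitsev [Za] recently obtained the explicit bound $24\,103\,053\,950\,976\,000$. To my knowledge, both questions were open for $r\ge3$.

**Theorem A.** *Let $X$ be a geometrically rationally connected threefold over a field $k$ of characteristic 0. If $\mathrm{Bir}_k(X)$ has an element of prime order $p$, then $t\le 6$.*

Every value $t\le6$ occurs. For $t\neq5$ this follows from [DI]. For $t=5$, take a nontrivial 5-dimensional representation of $\mathbb Z/11$ over $\mathbb Q(\sqrt{-11})$. A general invariant cubic is a form of the smooth Klein cubic threefold.

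**Corollary B.**

1. *$\mathrm{Cr}_3(\mathbb Q)$ has an element of prime order $p$ if and only if $p\le7$.*
2. *If $\operatorname{char}k=0$ and $t\ne5$, then $\mathrm{Cr}_3(k)$ has an element of order $p$ if and only if $\varphi(t)\le3$.*
3. $\mathrm{ed}_{\mathbb Q}(\mathbb Z/11)=\mathrm{ed}_{\mathbb Q}(\mathbb Z/13)=4$.

*Proof.* Parts 1 and 2 follow from Theorem A and [DI]. A group of essential dimension $\le3$ acts faithfully on a unirational threefold, which gives the lower bounds in part 3. The upper bound $\mathrm{ed}_{\mathbb Q}(\mathbb Z/p)\le\varphi(p-1)$ is due to Ledet [Le]. ∎

I do not decide whether $t=5$ can occur for a $k$-rational threefold. In large rank, however, Question 2 has a negative answer.

**Theorem C.** *Suppose $[k(\zeta_{47}):k]=23$, for example $k=\mathbb Q(\sqrt{-47})$ or $k=\mathbb F_2$. Then $\mathrm{Cr}_{21}(k)$ has an element of order 47, although $\varphi(23)=22$.*

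*Proof.* Let $G=\mathbb Z/47$ act on $\mathbb P^{22}_k$ through an irreducible 23-dimensional representation. Over $\bar k$ there are eigencoordinates $s_a$, indexed by the nonzero squares $a$ modulo 47. The Galois group permutes them transitively.

The 46 monomials $s_as_{4a}s_{42a}$ and $s_as_{9a}s_{37a}$ are distinct and $G$-invariant. Being singular at a given $k$-point imposes at most 24 linear conditions. So there is a $G$-invariant cubic $Y$ over $k$ with a singular $k$-point.

A linear factor of the equation of $Y$ would be some $s_a$, and then all 23 of the $s_a$ would be factors. Hence $Y$ is geometrically integral. Its triple points form a proper linear subspace stable under $G$ and Galois, so there are none. Projection from the double point shows that $Y$ is $k$-rational. The action of $G$ on $Y$ is faithful, because its fixed points in $\mathbb P^{22}$ are isolated. ∎

**Method.** The key idea for Theorem A comes from the work of Cheltsov, Pinardin and Prokhorov [CPP] on simple subgroups of $\mathrm{Cr}_3(\mathbb R)$. One runs the equivariant minimal model program (MMP) over the non-closed field. Tangent spaces and spaces of anticanonical sections are then representations over that field, where small faithful representations do not exist. Proposition 3.1 and Lemmas 3.4 and 5.1 adapt arguments of [CPP], and the use of anticanonical pairs goes back to Alexeev [Al].

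For a cyclic group we need four further ingredients: a volume bound from K-semistability, an inequality for invariant pluri-anticanonical systems, a Gorenstein model of minimal degree, and Lefschetz congruences on the graph of lines joining the fixed points.

Standard results of the MMP are used as in [KM, P2].

## 2. Set-up

Suppose Theorem A fails for a group $G$ of order $p$. Then $t\ge7$ and $p\ge11$. We may assume $k\subset\mathbb C$. Write $\zeta=\zeta_p$, and let $H\subset\mathbb F_p^\times$ be the image of the cyclotomic character, so $|H|=t$.

After an algebraic extension of $k$ that preserves $t$, we may assume:

- $\mathrm{Gal}(\bar k/k)$ is topologically generated by one element $\sigma$;
- degrees of finite extensions of $k$ involve only primes dividing $t$.

This Galois group is torsion-free by the Artin–Schreier theorem, so $\mathrm{Br}(k)=0$. Write $\sigma(\zeta)=\zeta^\eta$ and $\Gamma=G\times\mathrm{Gal}(\bar k/k)$.

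Points, subvarieties and linear systems are taken over $\bar k$. *Invariant* means stable under $\Gamma$, and *fixed* means fixed by $G$. Fix a generator of $G$. An eigenvector with eigenvalue $\zeta^w$ has *weight* $w\in\mathbb F_p$.

Let $W$ be a representation of $G$ over $k$, or over a regular extension of $k$. Its multiset of weights is stable under $H$. Hence
$$\dim W\equiv\dim W^G\pmod t,\qquad\text{and $W$ is trivial if }\dim W<t.\tag{2.1}$$

We use three kinds of birational models.

- A *model* is a normal projective $G$-threefold over $k$ that is $G$-birational to the given one.
- A *Fano model* is a model with $-K_X$ ample whose singularities are either terminal or Gorenstein canonical.
- A *Mori model* is a terminal Fano model with $\operatorname{rk}\mathrm{Cl}(X_{\bar k})^\Gamma=1$.

For a Fano model put
$$V_m=H^0(X,-mK_X),\qquad P_m=\dim V_m,\qquad v=(-K_X)^3 .$$

**Lemma 2.1.** *Let $X$ be a model.*

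*(a) Every action of $G$ on a geometrically rational curve or surface over a regular extension of $k$ is trivial. Consequently, a model that is an equivariant Mori fibre space is a Mori model.*

*(b) Let $Z\subsetneq X$ be an invariant irreducible subvariety. If $X$ has embedding dimension $\le6$ at a general point of $Z$, then $G$ acts nontrivially on $Z$. In particular, $Z$ is not a point, a rational curve or a rational surface.*

*(c) Let $x$ be a fixed terminal point of index $r\ge2$. The length of its Galois orbit is divisible by $t/e$ for some divisor $e\le3$ of $t$. If $r\ge3$, then $e\le2$.*

*Proof.* (a) The first claim is [S2, Theorem 4.1]; for a curve, multiply by $\mathbb P^1$. For the second, apply the first to the base and then to the generic fibre.

(b) Otherwise $\mathfrak m_Z/\mathfrak m_Z^2$ is a faithful representation over $k(Z)$, contrary to (2.1).

(c) Put $e=[k(x)(\zeta):k(x)]$. The orbit length is divisible by $t/e$, and we may assume $e>1$. Then $\omega_X^{[r]}$ has a $G$-invariant local generator over $k(x)$. So $G\times\mu_r$ acts on the index-one cover over $k(x)$.

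By the classification of terminal singularities [R2, §6], the $\mu_r$-eigenspaces in the cotangent space of the cover have dimension $\le3$, and dimension $\le2$ if $r\ge3$. The group $G$ acts nontrivially on one of them, and that eigenspace has dimension at least $e$. ∎

## 3. Invariant linear systems

We use Alexeev's lemma [Al, Lemma 1.22]: if $\mathcal M$ is a mobile linear system on a threefold and $(X,\mathcal M)$ is terminal, then $\mathcal M$ has only isolated base points, at smooth points of $X$ and of multiplicity one. Thus $\mathcal M$ is Cartier and nef. Its general member is smooth and avoids $\operatorname{Sing}X$.

**Proposition 3.1.** *Let $\mathcal M$ be an invariant base point free linear system of positive dimension on a smooth model $Y$. Then $K_Y+\mathcal M$ is pseudo-effective.*

*Proof.* If $K_Y+c\mathcal M$ is not pseudo-effective for some $c\ge1$, the equivariant $(K_Y+c\mathcal M)$-MMP ends with a Mori model $X$. On it, $(X,c\mathcal M)$ is terminal and $-K_X\sim_{\mathbb Q}\lambda\mathcal M$ with $\lambda>c$. A general $S\in\mathcal M$ is an ample Cartier divisor and a smooth del Pezzo surface.

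Suppose this happens for $c=1$. If $\lambda<2$, put $B=-K_X-S$. Since $B-S=K_X+2B$, Kawamata–Viehweg vanishing gives $h^0(B)\ge h^0(-K_S)\ge2$. The mobile part of $|B|$ is invariant and $\mathbb Q$-linearly equivalent to $-\mu K_X$ with $\mu<1/2$. We can therefore start again with this system and $c=2$. So we may assume $\lambda\ge2$.

If $\lambda>2$, then $(S,S|_S)$ is $(\mathbb P^2,\mathcal O(1))$, $(\mathbb P^2,\mathcal O(2))$ or a quadric surface. By vanishing, $|S|$ embeds $X$ as $\mathbb P^3$, the Veronese cone or a quadric.

If $\lambda=2$, vanishing lifts a section of $\mathcal O_S$ to a section of $K_X+2S$, so $-K_X\sim2S$. Then $X$ is a terminal del Pezzo threefold of degree $d=S^3$, with $h^0(S)=d+2$. We use the classification of these threefolds [Sh, KP].

In all cases $\mathcal O(S)$ is defined over $k$, since $\mathrm{Br}(k)=0$. It is $G$-linearizable, since a prime-to-$p$ multiple of $S$ is a multiple of $K_X$. Each case is now impossible.

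- The Veronese cone has a vertex, and for $d=1$ the system $|S|$ has a unique base point. This contradicts Lemma 2.1.
- For $\mathbb P^3$, a quadric, or $2\le d\le4$, the group $G$ acts trivially on $H^0(S)$. But $|S|$ defines a map of degree $\le2$.
- For $d=5$, the threefold is cut out by five quadrics in $\mathbb P^6$. By (2.1), $t=7$, the weights form one coset of $H$, and the five quadrics are $G$-invariant. But there are no invariant quadrics, because $-1\notin H$.
- For $d\ge6$, the threefold is $(\mathbb P^1)^3$, a $(1,1)$-divisor in $\mathbb P^2\times\mathbb P^2$, $\mathbb P^3$, or the blow-up of $\mathbb P^3$ at a point. It has at most one singular point, so it is smooth by Lemma 2.1. Then $G\subset\mathrm{Aut}^0(X)$, so $G$ lies in a $k$-torus of dimension $\le3$. Hence $\eta^{\pm1}$ is an eigenvalue modulo $p$ of a finite-order element of $\mathrm{GL}_3(\mathbb Z)$. Such elements have order $\le6$. ∎

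**Proposition 3.2.** *Let $X$ be a Fano model. Let $\mathcal M$ be an invariant linear system of positive dimension with $-K_X\sim_{\mathbb Q}\mathcal M+\Delta$ and $\Delta\ge0$.*

*(a) We have $\Delta=0$, the system $\mathcal M$ is mobile, and $(X,\mathcal M)$ is canonical. Hence there is a birational morphism of models $f:Y\to X$ with $(Y,\mathcal M_Y)$ terminal and $K_Y+\mathcal M_Y=f^*(K_X+\mathcal M)$.*

*(b) The system $\mathcal M$ is not a pencil. In particular, $\dim V_1^G\le1$.*

*Proof.* (a) Move the fixed part of $\mathcal M$ into $\Delta$. Resolve the base locus by a smooth model $\tilde X$. By Proposition 3.1 and log abundance for threefolds, $K_{\tilde X}+\tilde{\mathcal M}\sim_{\mathbb Q}N\ge0$.

Pushing forward to $X$ shows that $\Delta=0$ and that $N$ is exceptional. By the negativity lemma, $N$ is the discrepancy divisor of $(X,\mathcal M)$. A relative MMP over $X$ produces $Y$.

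(b) If $\mathcal M$ is a pencil, $G$ acts trivially on it. Let $S$ be a general member defined over $k$. The pair $(X,S)$ is plt, so $S$ has rational singularities. Vanishing gives $h^0(\mathcal O_S)=1$ and $h^1(\mathcal O_S)=0$.

The strict transform $S_Y$ is smooth with torsion canonical class. So it is a K3 or Enriques surface. The group $G$ acts faithfully on $S_Y$, and trivially on the line $H^0(2K_{S_Y})$. We obtain a symplectic automorphism of order $p$ of a K3 surface. But finite-order symplectic automorphisms have order at most 8 [Ni]. ∎

**Corollary 3.3.** *A Fano model has no invariant point.*

*Proof.* By Lemma 2.1, such a point would be Gorenstein canonical and not cDV. It is then the centre of a crepant divisor [KM, §5.3]. The system of anticanonical divisors through it contradicts Proposition 3.2(a). ∎

**Lemma 3.4.** *If $X$ is a Fano model and $D\sim_{\mathbb Q}-K_X$ is effective and invariant, then $(X,D)$ is log canonical.*

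*Proof.* Otherwise the log canonical threshold $c$ is less than 1. Since $-(K_X+cD)$ is ample, $(X,cD)$ has a unique minimal log canonical centre [Am], which is therefore invariant. By subadjunction [Ka] it is of Fano type. So it is a point, a rational curve or a rational surface. This contradicts Corollary 3.3 or Lemma 2.1(b). ∎

**Proposition 3.5.** *Every Fano model has $P_1\le18$.*

*Proof.* Taking a crepant terminalization and running the MMP does not decrease $P_1$. So let $X$ be a Mori model.

Suppose $X$ is Gorenstein. Then $-K_X$ is primitive in $\mathrm{Pic}(X_{\bar k})$, since a root of $-K_X$ would move and contradict Proposition 3.2. The threefold $X$ has a Fano smoothing with the same Picard lattice and canonical class [Na, JR].

If the Picard rank is 1, then $v\le22$. If it is larger, [P1, Theorem 1.2] applies. That theorem lists the smooth Fano threefolds whose Picard lattice has a finite symmetry group with invariants of rank one. Those of index one have $v\le30$. Hence $P_1=v/2+3\le18$.

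Suppose $X$ is not Gorenstein. Let $E$ be an invariant prime divisor over $X$. Averaging over $\Gamma$ and applying Lemma 3.4 gives $\operatorname{ord}_ED\le A_X(E)$ for every effective $D\sim_{\mathbb Q}-K_X$. So the expected vanishing order $S_X(E)$ is at most the log discrepancy $A_X(E)$. By Zhuang [Zh], this inequality for all invariant $E$ implies that $X_{\bar k}$ is K-semistable.

Liu's inequality [Li] now gives $v\le(4/3)^3\,\widehat{\mathrm{vol}}(x,X)$ at every point $x$. At a point of index $r$, the normalized volume is at most $27/r$ [LX, XZ]. Thus $v\le32$. Formula (4.1) below gives $P_1<v/2+3\le19$. ∎

## 4. The anticanonical system moves

**Lemma 4.1.** *Let $X$ be a Mori model, and let $r$ be the largest index of its points. Suppose $\dim V_m^G\ge n\ge m+1\ge3$. Then at least one of the following holds:*

*(i) $n\ge4$ and $p(n-3)\le m^3v$;*

*(ii) $p(n-2)\le\max(r,\,m-\tfrac12)\,m^2v$.*

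*Proof.* An $n$-dimensional subspace of $V_m^G$ defines a $G$-invariant map onto a nondegenerate variety $Z\subset\mathbb P^{n-1}$. Resolve it by a smooth model $f:Y\to X$. Let $M$ be the free part of the system, and put $L=f^*(-K_X)$.

If $\dim Z=1$, then $M$ is at least $n-1\ge m$ times an invariant pencil. This contradicts Proposition 3.2(b).

If $\dim Z=3$, the degree of $Y\to Z$ is divisible by $p$, and $\deg Z\ge n-3$. Since $M^3\le m^3v$, we get (i).

Now let $\dim Z=2$. Let $C$ be a general fibre of the Stein factorization $Y\to B$, let $g$ be its genus, and put $d=L\cdot C>0$. Then
$$(n-2)d\le L\cdot M^2\le m^2v .$$

Let $T$ be the minimal resolution of the normalization of a general member of $f_*M$. By adjunction, $(m-1)L|_T-K_T$ is $\mathbb Q$-effective. So is $mL|_T-C$, by intersecting with a second member through $C$. Since $C$ moves on $T$, we obtain
$$2g-2\le(2m-1)d .$$

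By Lemma 2.1(a), $G$ acts trivially on $B$, and hence faithfully on the generic fibre. Each fixed point of that fibre has $\zeta$ in its residue field. So the number $\nu$ of geometric fixed points is divisible by $t$. The Hurwitz formula
$$2g-2=p(2g'-2)+\nu(p-1)$$
then shows that either $2g-2\ge2p$, or $g=1$ and $G$ acts freely on $C$.

In the first case $p\le(m-\frac12)d$. In the second, $d=K_{Y/X}\cdot C$. The divisor $K_{Y/X}|_C$ is $G$-stable and its nonzero coefficients are at least $1/r$, so $p\le rd$. Both cases give (ii). ∎

**Proposition 4.2.** *Every Mori model has $P_1\ge2$.*

*Proof.* Reid's Riemann–Roch formula [R2], for a basket of points $\frac1r(1,-1,b)$, reads
$$P_m=\frac{m(m+1)(2m+1)}{12}v+2m+1-\sum_{(r,b)}\sum_{j=1}^m\frac{\overline{jb}\,(r-\overline{jb})}{2r},\tag{4.1}$$
where the bar denotes the residue modulo $r$. The positivity of $-K_X\cdot c_2(X)$ [IJL] gives
$$\sum_{(r,b)}\Bigl(r-\frac1r\Bigr)<24.\tag{4.2}$$
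Assume $P_1\le1$. By (4.1),
$$0<v=2P_1-6+\sum_{(r,b)} \frac{b(r-b)}{r}.\tag{4.3}$$
Let $N$ be the number of basket points of index 2.

**Case 1: some point has index at least 3.** There are at most 8 such points, so they are fixed. By Lemma 2.1(c), the number of basket points of each type with $r\ge3$ is divisible by $t/\gcd(t,2)\ge4$.

By (4.2), it follows that $t\in\{7,8,10,12,14,16\}$, only one such type occurs, and $N\le8$. So all non-Gorenstein points are fixed. If $t\ne12$, then $t/\gcd(t,2)$ divides $N$. If $t=12$, then $N$ is a sum of 4's and 6's.

Together with (4.2) and (4.3), this leaves the following cases. Here $r^a$ denotes $a$ points of index $r$.

| $t$ | $p\ge$ | basket | $P_1$ | $v$ | $m$ | $P_m$ |
|---|---|---|---|---|---|---|
| 7, 14 | 29 | $3^7$ | 1 | 2/3 | 4 | 12 |
| 8, 16 | 17 | $3^8$ | 1 | 4/3 | 2 | 3 |
| 8 | 17 | $2^4,3^4$ | 1 | 2/3 | 2 | 3 |
| 8 | 17 | $2^8,3^4$ | 1 | 8/3 | 2 | 7 |
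| 8 | 17 | $2^8,3^4$ | 0 | 2/3 | 3 | 5 |
| 8 | 17 | $2^4,4^4$ | 1 | 1 | 2 | 3 |
| 8 | 17 | $5^4$, $b=2$ | 1 | 4/5 | 2 | 3 |
| 10 | 11 | $2^5,3^5$ | 1 | 11/6 | 2 | 5 |
| 12 | 13 | $2^4,3^6$ | 1 | 2 | 2 | 5 |
| 12 | 13 | $4^6$ | 1 | 1/2 | 4 | 9 |

By (2.1), Lemma 4.1 applies with $n=5$ in the first row and with $n=P_m$ in the others. In every row, both (i) and (ii) fail.

**Case 2: all basket points have index 2.** If $P_1=0$, then $13\le N\le15$ and $P_2=2v+2=N-10$. If $P_1=1$, then $9\le N\le15$ and $P_2=2v+3=N-5$.

If $G$ acts trivially on $V_2$, Lemma 4.1 gives $p\le8$, a contradiction. So the action is nontrivial, which forces $P_1=1$. Then $V_2^G\neq0$, and hence $t\le N-6$. By Lemma 2.1(c), only $(t,N)=(7,14)$ and $(9,15)$ remain. In these cases $4v=12$ and $4v=14$ respectively, and $p\ge19$.

Let $S$ be the unique member of $|-K_X|$. Each $\Gamma$-orbit of its components is proportional to $-K_X$. So Lemma 3.4 shows that $S$ is reduced and consists of a single orbit. The number of its components divides $(2K_X)^2\cdot S=4v$ and involves only primes dividing $pt$. Hence $S$ is irreducible.

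Let $T$ be the minimal resolution of the normalization of $S$. Since $(X,S)$ is log canonical, $K_T+B\sim0$ for a reduced effective divisor $B$. Thus $T$ is K3, abelian, rational, or ruled over an elliptic curve. The group $G$ acts faithfully on $T$.

The K3 case is excluded as in Proposition 3.2(b), and the rational case by Lemma 2.1(a). In the other two cases, $G$ acts on the Albanese variety by a nontrivial translation, by (2.1) and Lemma 2.1(a). So $G$ acts freely on $T$. The linearized line bundle $-2K_X|_T$ then descends to $T/G$. This gives $p\mid4v$, a contradiction. ∎

## 5. A Gorenstein model of minimal degree

Let $X$ be a Fano model, and let $W\subset V_1$ be a subrepresentation with nontrivial action. By Lemma 2.1(a), the image of the map given by $|W|$ is a threefold. Apply Proposition 3.2(a) to $\mathcal M=|W|$. On the resulting model $Y$, the divisor $-K_Y\sim\mathcal M_Y$ is Cartier, nef and big. Its anticanonical model is a Gorenstein Fano model, and $H^0(-K_Y)\subset V_1$.

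Such a $W$ exists on any Mori model, by Propositions 4.2 and 3.2(b). **From now on, $X$ is a Gorenstein Fano model with $P_1$ as small as possible.** Put $\varepsilon=\dim V_1^G\in\{0,1\}$. By Proposition 3.5,
$$P_1=n+\varepsilon\le18,\qquad n\in\{t,2t\},\qquad v=2n+2\varepsilon-6 .$$
Put $U=V_1^\vee$, and let $\mathbb P(U)$ be the space of lines in $U$.

**Lemma 5.1.** *The system $|-K_X|$ embeds $X$ in $\mathbb P(U)$, and the ideal of $X$ is generated by quadrics.*

*Proof.* A nonempty base locus would be a point or a smooth rational curve [Sh]. Both are excluded by Corollary 3.3 and Lemma 2.1.

If the lemma fails, then the anticanonical image, or the intersection of the quadrics containing it, is a variety $Z$ of minimal degree and of dimension 3 or 4 [CPS]. Since $P_1\ge7$, we have $\deg Z\ge3$. So $Z$ is a cone, possibly with empty vertex, over a rational normal scroll or the Veronese surface.

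Thus $Z$ is canonically fibred over a rational curve or surface, in linear spaces of dimension $\le3$. By Lemma 2.1(a) and (2.1), $G$ acts trivially on $Z$. This is impossible, since $Z$ spans $\mathbb P(U)$. ∎

**Lemma 5.2.** *Let $n=2t$. A fixed point defined over $k(\zeta)$ is a smooth point of $X$, and no line on $X$ joins it to one of its conjugates.*

*Proof.* The conjugates span an invariant subspace $\Lambda\cong\mathbb P^{t-1}$. Let $W$ be the space of linear forms vanishing on $\Lambda$, and construct $f:Y\to X$ as above. By minimality, $H^0(-K_Y)=V_1$. Since $|-K_X|$ is free, $f$ is crepant, and so $\mathcal M_Y=f^*|W|$.

By Alexeev's lemma, $f^{-1}(X\cap\Lambda)$ is a finite set of smooth points. By Zariski's main theorem, so is $X\cap\Lambda$. ∎

**Lemma 5.3.** *Let $n=2t$. There is no plane $\Pi$ on which the quadrics through $X$ restrict to a pencil of conics without a common component.*

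*Proof.* Suppose $\Pi$ exists. Then the syzygies of the ideal of $X$ are not generated by linear ones. Indeed, two coprime conics have no linear syzygy. So a linear presentation would give a surjection $\mathcal I_X\otimes\mathcal O_\Pi\to\mathcal O_\Pi(-2)^{\oplus2}$ from a sheaf of generic rank one.

A general curve section $C$ is a non-trigonal canonical curve of genus $P_1-2\ge12$, with the same graded Betti numbers as $X$. We use two theorems.

- A non-trigonal canonical curve of genus $\ge11$ whose syzygies are not generated by linear ones is tetragonal [Vo].
- A complete base point free $g^1_d$ on a smooth curve of genus $>d^2/4+d+2$ on a K3 surface is cut out by an elliptic pencil [R1].

By the first, $C$ has a rational function $\psi$ of degree 4.

We also need a uniqueness statement. On the minimal resolution of a general hyperplane section, any two nef divisors $E_1,E_2$ of degree $\le4$ satisfy $E_1\cdot E_2=0$. Indeed, since $v\ge22$, the Hodge index theorem gives $E_i^2=0$ and $E_1\cdot E_2\le1$. Two elliptic pencils cannot have intersection number 1.

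Consider the pencil of hyperplane sections through $C$. On its geometric generic member, $\psi$ extends uniquely to a function whose fibres are elliptic quartics. By uniqueness, this extension descends to a rational function on $X$. Let $F$ be a general fibre of that function and $S$ a general member of the pencil. Then $F|_S=E+aC$ with $E$ an elliptic quartic. The sheaf $\mathcal F=\mathcal O_X(F-aS)$ restricts to $\mathcal O_S(E)$.

Since $S$ is cut out by quadrics, $E$ is not a plane curve, so it is projectively normal. Hence $H^1(S,jC-E)=0$ for $j\ge1$, and by duality $H^1(S,E-jC)=0$. As $\mathcal F$ is reflexive, $H^1(\mathcal F(-j))=0$ for $j\gg0$. Descending induction gives $H^1(\mathcal F(-1))=0$, so $h^0(\mathcal F)\ge2$.

Thus $X$ has a pencil of irreducible surfaces of degree $\le4$. By the uniqueness statement, this pencil is unique, hence invariant. Since $4<v$, this contradicts Proposition 3.1. ∎

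## 6. Fixed points and lines

The threefold $X$ has a fixed point, by the holomorphic Lefschetz formula on a resolution. If $\varepsilon=1$, let $o\in\mathbb P(U)$ be the point of weight 0. By Corollary 3.3, $o\notin X$. So every fixed point of $X$ has nonzero weight.

Let $T_x$ denote the embedded tangent space of $X$ at $x$. Since $X$ is cut out by quadrics:

- distinct points $x,x'\in X$ are joined by a line on $X$ if and only if $x'\in T_x$;
- points that are pairwise joined span a linear subspace of $X$, so no four independent points are pairwise joined.

Let $x\in X$ be a fixed point of weight $w$. The cone over $T_x$ has weights $w,wc_1,wc_2,\dots$. Call the $c_i$ the *ratios* at $x$, and put $a_i=c_i-1$. The tangent weights are then $wa_i$. The equivariant isomorphism $\mathcal O(1)\cong\omega_X^{-1}$ gives the first relation in each of the following two cases.

- If $x$ is smooth, then $\sum a_i=-1$, that is, $\sum c_i=2$. Put
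$$\delta_x=\frac1{a_1a_2a_3},\qquad\kappa_x=\frac{1-\sum a_i^2}2=\sum_{i<j}a_ia_j .$$
- If $x$ is a hypersurface singularity, assign weight $wa_i$ to the $i$-th local coordinate. The equation then has weight $wd$ with $d=1+\sum a_i$. Put
$$\delta_x=\frac d{a_1a_2a_3a_4},\qquad\kappa_x=\frac{1+d^2-\sum a_i^2}2 .$$

All identities involving weights are in $\mathbb F_p$.

**Lemma 6.1.** *Suppose every fixed point is smooth or a hypersurface singularity, and no ratio equals 1. Then, in $\mathbb F_p$,*
$$v=-\sum_x\delta_x,\qquad24=-\sum_x\delta_x\kappa_x .$$

*Proof.* The Lefschetz formula for isolated complete intersection fixed points [BFQ] expresses the trace of pull-back on $H^*(X,\mathcal O(j))$ as
$$\sum_x\zeta^{jw}\frac{1-\zeta^{wd}}{\prod(1-\zeta^{wa_i})}.$$
At smooth points the factor $1-\zeta^{wd}$ is omitted.

Multiply by $(1-\zeta)^3$ and apply the homomorphism $\mathbb Z[\zeta]\to\mathbb F_p[y]/(y^4)$ given by $\zeta\mapsto e^y$. It follows that $\chi(\mathcal O(j))$ equals, modulo $p$, the constant term of the above sum expanded in $y$. With $s=j+\frac12$, this says
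$$\frac v6s^3+\Bigl(2-\frac v{24}\Bigr)s=-\sum_x\delta_x\Bigl(\frac{s^3}6-\frac{(1-2\kappa_x)s}{24}\Bigr).$$
Compare coefficients. ∎

**Lemma 6.2.** *Let $\ell\subset X$ be a line not contained in $\operatorname{Sing}X$. Let $\mathcal N$ be $\mathcal I_\ell/\mathcal I_\ell^2$ modulo torsion. Let $R$ be the zero divisor of the natural map $\wedge^2\mathcal N\otimes\omega_\ell\to\omega_X|_\ell$.*

*(a) The divisor $R$ is supported in $\operatorname{Sing}X$, and $\deg\mathcal N(1)=3-\deg R$.*

*(b) If $\ell$ contains two hypersurface singular points of $X$, then some plane through $\ell$ lies in $T_x$ for all $x\in\ell$.*

*Proof.* The map is an isomorphism at smooth points of $X$, and $K_X\cdot\ell=-1$. This gives (a).

At a hypersurface singularity, the image of $\Omega^3_X\to\omega_X$ lies in $\mathfrak m\,\omega_X$. So in (b) we have $\deg\mathcal N(1)\le1$. This rank two bundle is generated by the linear forms vanishing on $\ell$, so it has a trivial quotient. That quotient is a nonzero functional on these forms, and it defines the required plane. ∎

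**Proposition 6.3.** *The following configuration is impossible. The fixed scheme of $X$ consists of $n$ independent reduced points $x_i=\sigma^ix_0$, $i\in\mathbb Z/n$. The space $T_{x_0}$ is spanned by some of these points and possibly $o$.*

*Proof.* Let $J$ be the set of $j\ne0$ such that $x_0$ and $x_j$ are joined by a line on $X$. Then $J=-J$. The ratios at each $x_i$ are the $\eta^j$ with $j\in J$, together with 0 if $o\in T_{x_0}$. None of them equals 1.

We first show that $x_0$ is smooth or cDV. Otherwise a crepant divisor is centred at $x_0$. Let $s_j$ be the coordinate dual to $x_j$. For $j\neq0$, it vanishes at $x_0$, and it lies in $\mathfrak m_{x_0}^2$ if $j\notin J$. Lemma 3.4, applied to $\frac1n\sum\operatorname{div}s_j$, gives
$$|J|+2(n-1-|J|)\le n .$$
So $|J|\ge n-2$. Since $n\ge7$, four of the points are then pairwise joined, a contradiction.

Lemma 6.1 now gives
$$v=-n\delta,\qquad24=v\kappa,\qquad v=2n+2\varepsilon-6.\tag{6.1}$$

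**Case 1: $x_0$ is smooth.** The ratios are $(0,h,h^{-1})$ or $(-1,h,h^{-1})$, and their sum is 2. The first option forces $h=1$, which is excluded.

In the second, $h^2-3h+1=0$, $\delta=1/2$ and $\kappa=-3$. By (6.1), $n=16$ and $v=-8$ in $\mathbb F_p$, so $p\mid34+2\varepsilon$. Hence $p=17$. But the discriminant 5 is not a square modulo 17.

In the remaining cases, $x_0$ is a double point. Let $Q$ be the quadratic part of its equation, in coordinates $z_j$ ($j\in J$) and possibly $z_o$. No $z_j^2$ with $j\in J$ occurs in $Q$, because the corresponding axis lies on $X$. The relation $d=1+\sum a_i$ gives:

> (∗) If a product of two distinct coordinates occurs in $Q$, then the ratios of the other two coordinates add up to 1.

**Case 2: $x_0$ is singular and $o\in T_{x_0}$.** Here $\varepsilon=1$ and the ratios are $0,-1,h,h^{-1}$. Put $u=h+h^{-1}-2\neq0$. Then
$$d=u-2,\qquad\delta=\frac{2-u}{2u},\qquad\kappa=-3u .$$
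Since $d\ne-2$, the term $z_o^2$ does not occur. By (∗), $u=-1$ or $u=1/2$.

The last two equations of (6.1) give $(v,n)=(8,6)$ or $(-16,-6)$ respectively. In both cases the first equation gives $v=9$. This is impossible for $p\ge11$.

**Case 3: $x_0$ is singular and $o\notin T_{x_0}$.** Write $J=\{\pm i,\pm j\}$ and put
$$h=\eta^i,\quad h'=\eta^j,\quad u=h+h^{-1}-2,\quad u'=h'+h'^{-1}-2 .$$
Then
$$d=u+u'+1,\qquad\delta=\frac d{uu'},\qquad\kappa=1+uu' .$$
We claim that, after renaming, one of the following holds:

- (α) $\{u,u'\}=\{-1,-3\}$;
- (β) $h'=h^2$ and $h^3-h^2+1=0$.

Suppose first that $j\ne\pm2i$ and $i\ne\pm2j$. If $z_l$ occurs in $Q$, then the line $x_0x_l$ is not contained in $\operatorname{Sing}X$. By Lemma 6.2(b), some third point is joined to both $x_0$ and $x_l$. This forces $3l=0$. So we may assume $3i=0$ and $Q=z_iz_{-i}$. Then $u=-3$, and (∗) gives $u'=-1$.

Otherwise we may assume $j=2i$. Then $X$ contains the planes $x_0x_ix_{2i}$, $x_0x_ix_{-i}$ and $x_0x_{-i}x_{-2i}$. So $Q$ involves only $z_{2i}z_{-2i}$, $z_{2i}z_{-i}$ and $z_{-2i}z_i$. By (∗), either $h+h^{-1}=1$, which gives (α), or $h+h^{-2}=1$ after possibly inverting $h$, which gives (β). This proves the claim.

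In case (α), $\delta=-1$ and $\kappa=4$, so $n\equiv6\pmod p$. But $0<n-6<p$.

In case (β), $uu'=h^{-1}$ and $d=h-2$. So $v=nh(2-h)$ and $24=n(h+1)(2-h)$. Eliminating $n$ and $v$ from (6.1) gives
$$5h^2-9h+6=0\ \text{ if }\varepsilon=0,\qquad7h^2-13h+10=0\ \text{ if }\varepsilon=1 .$$
The resultants of these polynomials with $h^3-h^2+1$ are 11 and 7. Hence $p=11$, $h=9$ and $n\equiv5\pmod{11}$. But $p=11$ forces $n=t=10$. ∎

If $n=t$, all weight spaces of $U$ are one-dimensional, and the configuration of Proposition 6.3 occurs. Therefore $n=2t$.

## 7. The case $n=2t$

Now $(t,v)$ is one of $(7,22)$, $(7,24)$, $(8,26)$, $(8,28)$, $(9,30)$, and $p\ge17$. Write $w(x)$ for the weight of a fixed point.

**Lemma 7.1.** *Let $x\ne x'$ be fixed points of $X$ that are not joined by a line on $X$. If a fixed point $y\notin X$ lies in $T_x\cap T_{x'}$, then $w(x)+w(x')=2w(y)$.*

*Proof.* On the plane $xx'y$, the quadrics through $X$ restrict to a $G$-stable subspace of $\langle s_y^2,\,s_xs_{x'}\rangle$. Both monomials occur in it. By Lemma 5.3 it is one-dimensional, so the two monomials have the same weight. ∎

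It follows that $o\notin T_x$ for every fixed point $x$. Otherwise $x,\sigma x,\sigma^2x,\sigma^3x$ would be pairwise joined, because no two of their weights add up to 0.

The nonzero weights of $U$ form either two cosets of $H$, or one coset with multiplicity 2. In the latter situation, let $\ell_w\subset\mathbb P(U)$ be the line of weight $w$. Its intersection with $X$ is cut out by quadrics. This leaves four cases.

**Case A: there are two cosets, and $X$ has $t$ fixed points.** By Lemma 5.2, these points are smooth and no two are joined. So each $T_x$ contains three of the $t$ coordinate points belonging to the other coset. Some point of that coset therefore lies in three tangent spaces. By Lemma 7.1, two distinct fixed points then have the same weight, a contradiction.

**Case B: $X$ has $2t$ fixed points.** Each $T_x$ is spanned by fixed points of $X$. This is clear when there are two cosets.

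When there is one coset, suppose $T_x\cap\ell_{w'}$ is a single point not on $X$. On the plane $\langle x,\ell_{w'}\rangle$, the quadrics through $X$ restrict to $\langle s's'',\,s_x\lambda\rangle$. Here $s's''$ defines $X\cap\ell_{w'}$, and the linear form $\lambda$ defines $T_x\cap\ell_{w'}$. This contradicts Lemma 5.3.

By Proposition 6.3, the fixed points form two Galois orbits of length $t$. By Lemma 5.2 they are smooth, and each is joined to three points of the other orbit. The ratios on one orbit are distinct elements $c_1,c_2,c_3\ne1$ of a single coset of $H$. On the other orbit they are $c_1^{-1},c_2^{-1},c_3^{-1}$. Thus
$$\sum c_i=\sum c_i^{-1}=2.\tag{7.1}$$

Put $q=c_1c_2c_3$. On the first orbit, $\delta=1/(1-q)$ and $\kappa=2q-1$. On the second, replace $q$ by $q^{-1}$. Lemma 6.1 gives $v=-t$ and $24=3t$ in $\mathbb F_p$. Hence $t=8$ and $p\mid34+2\varepsilon$, so $p=17$.

The triples of distinct elements $\neq1$ with sum 2 in a single coset of the squares in $\mathbb F_{17}^\times$ are
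$$\{2,4,13\},\ \{2,8,9\},\ \{8,13,15\},\ \{3,5,11\},\ \{3,6,10\},\ \{10,12,14\}.$$
Their inverses add up to $9,9,10,10,4,16$ respectively. This contradicts (7.1).

**Case C: there is one coset, and $X\cap\ell_w$ is a single point $x$.** This point is defined over $k(\zeta)$, so it is smooth. The fixed scheme is therefore reduced at $x$, and the ratios $c_i$ lie in $H\setminus\{1\}$.

Let $e$ represent $x$, and let $f$ be a tangent eigenvector of weight $wc_i$. By Lemma 5.2, $[f]\notin X$. So some quadric $Q$ through $X$, of weight $2wc_i$, has $Q(f)\ne0$. Take an arc $e+\tau f+\tau^2f'+\cdots$ on the cone over $X$. Then $Q(f)+2Q(e,f')=0$, so $U$ has the weight $w(2c_i-1)$. Thus $2c_i-1\in H\cup\{0\}$.

By Lemma 6.1, the elementary symmetric functions of the $a_i$ are $-1$, $24/v$ and $-t/v$. Therefore
$$A:=\prod c_i=\frac{24-t}v,\qquad B:=\prod(2c_i-1)=\frac{96-8t-v}v .$$
In each of the five cases $B\ne0$, so $A^t=B^t=1$. The table shows that this is impossible for $p\ge17$.

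| $(t,v)$ | $A$ | $B$ | $p$ divides |
|---|---|---|---|
| (7, 22) | 17/22 | 9/11 | $\gcd(11^7-9^7,\ 18^7-17^7)=1$ |
| (7, 24) | 17/24 | 2/3 | $\gcd(3^7-2^7,\ 17^7-16^7)=1$ |
| (8, 26) | 8/13 | 3/13 | $\gcd(13^8-3^8,\ 8^8-3^8)=5$ |
| (8, 28) | 4/7 | 1/7 | $\gcd(7^8-1,\ 4^8-1)=15$ |
| (9, 30) | 1/2 | −1/5 | $\gcd(2^9-1,\ 5^9+1)=7$ |

**Case D: there is one coset, and $\ell_w\subset X$.** By Lemma 5.2, all $k(\zeta)$-points of $\ell_w$ are smooth points of $X$. At the smooth points $x\in\ell_w$, the cone over $T_x$ has constant weights $w,w,w_1,w_2$ with $w_i\ne0,w$. We have $w_1\ne w_2$, since otherwise $X$ would contain $\langle\ell_w,\ell_{w_1}\rangle\cong\mathbb P^3$.

The map $\ell_w\to\ell_{w_i}$, $x\mapsto T_x\cap\ell_{w_i}$, is defined by bilinear equations. So it is constant or an isomorphism. If it were constant, its value $y$ would be a $k(\zeta)$-point with $T_y\supset\ell_w$. The two normal weights at $y$ would then coincide, which we have just excluded.

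So both maps are isomorphisms, and $\mathcal N(1)\cong\mathcal O(1)^{\oplus2}$ on $\ell_w$. By Lemma 6.2(a), the divisor $R$ has degree 1. It is therefore a singular point of $X$ defined over $k(\zeta)$, contrary to Lemma 5.2.

All cases are impossible. This proves Theorem A. ∎
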